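# Hard to Mimic: doubly exponential cut sparsifiers via systems of local functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A *mimicking network* for a capacitated graph $G$ with $k$ terminals is a graph on the same terminals in which every bipartition of the terminals has the same minimum cut value as in $G$. Hagerup, Katajainen, Nishimura and Ragde showed in 1998 that $2^{2^k}$ vertices always suffice. The best known lower bound is $2^{\Omega(k)}$, and it has been open whether the truth is singly or doubly exponential.

We show that the worst-case size is $2^{\Theta(2^k/\sqrt k)}$. The lower bound applies to arbitrary mimicking networks, with real capacities and no structural relation to $G$. The proof adapts an idea from the complexity of Boolean networks: a few unknown local functions, constrained by small gadgets, can hold an exponentially long computation. The same construction shows that deciding the validity of a linear inequality between minimum terminal cuts, also known as a holographic entropy inequality, is EXPTIME-complete.

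**Keywords:** mimicking networks, vertex sparsification, Lipschitz extension, holographic entropy cone, EXPTIME.

## 1 Introduction

### 1.1 Background

Consider an undirected graph $G$ with non-negative capacities and a set $K$ of $k$ *terminals*. For $S\subseteq K$, let $\mathrm{cut}_G(S)$ be the minimum capacity of a cut separating $S$ from $K\setminus S$. These numbers determine which flows can be routed through $G$ between its terminals. A graph $H$ on the same terminals with $\mathrm{cut}_H=\mathrm{cut}_G$ can therefore replace $G$ in a flow computation. It is called a *mimicking network*, or an exact cut sparsifier. The notion was introduced in [11] to compute flows in graphs of bounded treewidth. The basic question is to determine $\mu(k)$, the least $s$ such that every graph with $k$ terminals has a mimicking network with at most $s$ vertices.

Work on this question has gone in three directions. The first concerns upper bounds. Merging the vertices that lie on the same side of every minimum terminal cut gives $\mu(k)\le 2^{2^k}$ [11]. A finer count gives $\mu(k)\le 2^{O(2^k/\sqrt k)}$ [7, 14]. The second concerns lower bounds. Krauthgamer and Rika [15] and, independently, Khan and Raghavendra [14] proved $\mu(k)\ge 2^{\Omega(k)}$. The third concerns restricted classes. Planar graphs have mimicking networks of size $2^{O(k)}$ [15], and this is optimal [13]; see [9] for more recent results. To our knowledge, the exponential gap between the general bounds has not been narrowed.

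The same objects appear in quantum gravity. The functions $\mathrm{cut}_G$ form a polyhedral cone, the *holographic entropy cone* on $k-1$ parties [3]. The linear inequalities valid on this cone are the *holographic entropy inequalities*. The number of vertices needed to realize its extreme rays is studied in [1].

### 1.2 Contributions

**Size of mimicking networks.** We determine $\log\mu(k)$ up to a constant factor.

**Theorem 1.** *There is a constant $c>0$ such that, for all sufficiently large $k$,*
$$2^{\,c\,2^k/\sqrt k}\ \le\ \mu(k)\ \le\ 3^{\binom{k-1}{\lfloor (k-1)/2\rfloor}}.$$
*In particular, $\log\mu(k)=\Theta(2^k/\sqrt k)$.*

The upper bound is the known one, and our contribution is the lower bound. The hard graphs have integer capacities. They can be made simple and unweighted by replacing each unit of capacity with a path of length two. We have not tried to optimize $c$, which is very small.

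Theorem 1 also applies to extreme rays. Every point of the holographic entropy cone is a sum of at most $2^k$ points on extreme rays, and gluing graphs along their terminals adds their cut functions. Hence some extreme ray needs at least $\mu(k)/2^k$ vertices.

**Complexity of cut inequalities.** We then consider the following decision problem.

> **Cut Inequality**
> **Input:** a set $K$ and integers $\gamma_S$ for $S\subseteq K$.
> **Question:** is $\sum_S\gamma_S\,\mathrm{cut}_G(S)\ge0$ for every graph $G$ with terminal set $K$?

**Theorem 2.** *Cut Inequality is EXPTIME-complete. This holds both when the input lists only the non-zero coefficients and when it lists all $2^{|K|}$ of them.*

**From Boolean networks to cuts.** Our starting point is the work of Bridoux, Gadouleau, Kutner and Richard [6], which builds on [5]. They prove that it is NEXPTIME-complete to decide whether a digraph is the interaction graph of a Boolean network with a unique fixed point. Their instance prescribes only the in-neighborhood of each local function, so the truth tables are free to store an exponentially large witness. A small gadget is plugged in for each constraint, and it tests that constraint on all configurations at once.

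We use this scheme with the coordinates of a Lipschitz map into $\ell_1$ as local functions. The link between such maps and cut inequalities is the "proof by contraction" of [3].

The new difficulty is the budget. The reduction of [6] spends gadgets on every gate of a circuit, and each of our gadgets costs terminals. To reach the upper bound we must operate a register of $m$ cells with only $\log_2m+\frac12\log_2\log_2m+O(1)$ terminals. We do this by testing many equalities with one gadget, and by letting all gadgets share one family of terminals that addresses the cells.

**Comparison with earlier lower bounds.** The bounds of [14, 15] rest on the dimension of the set of cut functions. This dimension is below $2^k$, so such arguments cannot give a doubly exponential bound. Karpov, Pilipczuk and Zych-Pawlewicz [13] constructed graphs on which the merging procedure of [11] leaves doubly exponentially many vertices. That result concerns the procedure, and does not bound other mimicking networks. We instead construct a linear inequality which is false, but which holds for every graph with fewer than $2^{c2^k/\sqrt k}$ vertices. A graph violating it has no small mimicking network of any kind.

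## 2 Preliminaries

### 2.1 Definitions and notations

We write $[m]=\{1,\dots,m\}$, and $\|\cdot\|$ is always the $\ell_1$ norm.

A *network* $G$ consists of a finite vertex set $V(G)$, a set of terminals $K\subseteq V(G)$, and a real capacity $c_{uv}\ge0$ for each unordered pair of vertices. For $U\subseteq V(G)$, let $c(U)$ be the total capacity of the pairs with exactly one vertex in $U$. For $S\subseteq K$, set
$$\mathrm{cut}_G(S)=\min\{c(U): U\cap K=S\}.$$
Thus $\mathrm{cut}_G(\emptyset)=\mathrm{cut}_G(K)=0$. A network $H$ *mimics* $G$ if it has the same terminals and $\mathrm{cut}_H=\mathrm{cut}_G$. We have $\mu(k)\le\mu(k+1)$: add an isolated terminal, take a mimicking network, and turn the extra terminal into an ordinary vertex.

An *extension problem* $\mathcal E$ consists of:

- a finite set $L$ of *directions*, with rational weights $\alpha_l\ge0$;
- a set of *terminals* $K\subseteq\Omega$, where $\Omega=2^L$;
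- a finite set $J$ of *coordinates* and a map $y:K\to\mathbb Q^J$.

The cube $\Omega$ carries the distance $d(p,p')=\sum_{l\in p\triangle p'}\alpha_l$. For $K\subseteq W\subseteq\Omega$, an *extension on $W$* is a map $f:W\to\mathbb R^J$ which agrees with $y$ on $K$ and satisfies $\|f(p)-f(p')\|\le d(p,p')$ for all $p,p'\in W$. When $W=\Omega$, it suffices to check the edges of the cube.

For a network $G$ with terminal set $K$, define
$$\mathsf A(G)=\sum_{l\in L}\alpha_l\,\mathrm{cut}_G(\{t\in K:l\in t\}),\qquad 
\mathsf B(G)=\sum_{j\in J}\int_{\mathbb R}\mathrm{cut}_G(\{t\in K:y_j(t)>s\})\,ds.$$
Each integrand is a step function with bounded support. So $\mathsf A$ and $\mathsf B$ are rational linear combinations of the values of $\mathrm{cut}_G$, computable from $\mathcal E$ in polynomial time. We say that $G$ *violates* $\mathcal E$ if $\mathsf B(G)>\mathsf A(G)$. If $G$ violates $\mathcal E$, so does every network that mimics $G$.

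### 2.2 Basic results

The first part of the next lemma is the contraction argument of [3], with the number of points recorded. The second part is linear programming duality; see [2, 16] for related converses.

**Lemma 3.** *Let $\mathcal E$ be an extension problem.*

*(a) If $H$ violates $\mathcal E$, then there is a set $W$ with $K\subseteq W\subseteq\Omega$ and $|W|\le|V(H)|$ on which no extension exists.*

*(b) If no extension exists on $\Omega$, then some network with integer capacities violates $\mathcal E$.*

*Proof.* (a) For each $l\in L$, choose a set $U_l$ attaining $\mathrm{cut}_H(\{t:l\in t\})$, and let $p(v)=\{l:v\in U_l\}$. Then $p(t)=t$ for every terminal, and
$$\sum_{uv}c_{uv}\,d(p(u),p(v))=\mathsf A(H).$$
Let $W=p(V(H))$, and suppose that $f$ is an extension on $W$. The set $\{v:f_j(p(v))>s\}$ meets $K$ in $\{t:y_j(t)>s\}$. Integrating its capacity over $s$ and summing over $j$ gives
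$$\mathsf B(H)\le\sum_{uv}c_{uv}\,\|f(p(u))-f(p(v))\|\le\mathsf A(H),$$
a contradiction.

(b) Let $P$ be the set of vectors $x$, indexed by the edges of the cube, for which some map $f:\Omega\to\mathbb R^J$ agrees with $y$ on $K$ and satisfies $x_{pp'}\ge\|f(p)-f(p')\|$ on every edge. Then $P$ is a non-empty rational polyhedron, closed under increasing entries. By hypothesis it does not contain the vector $d$ of edge lengths. Hence there is an integer vector $c\ge0$ with $c\cdot x>c\cdot d$ for all $x\in P$.

Let $G$ be the cube with capacities $c$. The cuts $\{p:l\in p\}$ show that $\mathsf A(G)\le c\cdot d$. For $j\in J$, let $a_0<\dots<a_h$ be the values of $y_j$, and let $U_i$ attain $\mathrm{cut}_G(\{t:y_j(t)\ge a_i\})$. Set
$$f_j=a_0+\sum_{i=1}^h(a_i-a_{i-1})\mathbf 1_{U_i}.$$
Then $f$ agrees with $y$ on $K$. By the triangle inequality and the choice of $c$,
$$\mathsf B(G)\ge\sum_{pp'}c_{pp'}\|f(p)-f(p')\|>c\cdot d\ge\mathsf A(G).\qquad∎$$

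A *configuration* on a finite set $D$ is a subset $z\subseteq D$. A map $T:2^D\to\mathbb R^J$ is *$\lambda$-graded* if $T(\emptyset)=0$, every $T_j$ is non-decreasing, and $\sum_jT_j(z)=\lambda|z|$ for all $z$. Such a map moves by exactly $\lambda$ along each edge of $2^D$. Conversely, two values are enough to force a map to be graded.

**Lemma 4.** *Let $F:2^D\to\mathbb R^J$ move by at most $\lambda$ along each edge. Suppose that the entries of $F(D)-F(\emptyset)$ are non-negative and sum to $\lambda|D|$. Then $F-F(\emptyset)$ is $\lambda$-graded. In particular, $F_j$ is constant whenever $F_j(D)=F_j(\emptyset)$.*

*Proof.* Along a maximal chain from $\emptyset$ to $D$, the sum $\sum_jF_j$ increases by $\lambda|D|$ in $|D|$ steps, each of norm at most $\lambda$. So it increases by exactly $\lambda$ at each step, and no coordinate decreases. Every edge lies on a maximal chain. ∎

## 3 Upper bounds

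We first recall the argument of [7, 11, 14].

**Theorem 5.** $\mu(k)\le3^{\binom{k-1}{\lfloor (k-1)/2\rfloor}}$.

*Proof.* Fix a terminal $t_0$. For $S\subseteq K\setminus\{t_0\}$, let $U_S$ be a smallest set attaining $\mathrm{cut}_G(S)$. If $S\subseteq S'$, then submodularity of $c$ shows that $U_S\cap U_{S'}$ also attains $\mathrm{cut}_G(S)$, so $U_S\subseteq U_{S'}$. Thus each vertex $v$ defines a monotone Boolean function $S\mapsto[v\in U_S]$ of $k-1$ variables, and distinct terminals define distinct functions.

Merge the vertices that define the same function. No minimum cut decreases, and every $U_S$ survives, so the result mimics $G$. By Hansel's theorem [12], there are at most $3^{\binom{n}{\lfloor n/2\rfloor}}$ monotone Boolean functions of $n$ variables. ∎

**Theorem 6.** *Cut Inequality is in EXPTIME.*

*Proof.* Take a direction of weight $\gamma_S$ for each $S$ with $\gamma_S>0$, and a private direction of weight $0$ for each terminal. Identify a terminal $t$ with the point formed by its private direction and the directions $S\ni t$. For each $S$ with $\gamma_S<0$, take a coordinate with $y_S=|\gamma_S|\mathbf 1_S$. Then $\mathsf A(G)-\mathsf B(G)=\sum_S\gamma_S\,\mathrm{cut}_G(S)$.

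By Lemma 3, the inequality is valid if and only if an extension exists on $\Omega$. This is the feasibility of a linear program of size exponential in the input. ∎

## 4 Graded systems

In this section we impose a convex constraint on all the values of a graded map, at a cost of six terminals.

A *graded system* consists of finite sets $D$ and $J$, an integer $\lambda\ge1$, and the following data.

- A family $\Pi\subseteq2^D$ containing $\emptyset$ and $D$, with prescribed values $\tau:\Pi\to\mathbb Q^J$. We require that $\tau(\emptyset)=0$, and that the entries of $\tau(D)$ are non-negative and sum to $\lambda|D|$.
- A list of *constraints* of the form
$$\|T(z)-\theta\|+\|T(z)-\theta'\|\le c,\tag{1}$$
where $\theta,\theta'\in\mathbb Q^J$ and $c\in\mathbb Q$.

A *candidate* is a $\lambda$-graded map $T:2^D\to\mathbb R^J$ which agrees with $\tau$ on $\Pi$. It *fails at* $z$ if some constraint is false at $z$. A *solution* is a candidate that fails nowhere.

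**Theorem 7.** *Given a graded system with $q$ constraints, we can construct in polynomial time an extension problem with $|\Pi|+6q$ terminals. Its points are pairs $(I,z)$ with $z\subseteq D$, and it has the following properties.*

*(a) If an extension exists on $\Omega$, then the system has a solution.*

*(b) Let $T$ be a candidate and let $K\subseteq W\subseteq\Omega$. If $T$ fails at $z$ for no $(I,z)\in W$, then an extension exists on $W$.*

*Proof sketch.* One copy of $2^D$ holds $T$. Each constraint adds three copies, which form a square with the first. Lemma 4 leaves each new copy a single free function, which only transfers length from one side of the square to the next. The perimeter of the square is then a constant plus the left-hand side of (1).

*Proof.* For each constraint, put $\delta=\|\theta-\theta'\|$ and $e=(c+\delta)/4$. Choose an integer $\kappa\ge1$ such that, for every constraint,
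$$\kappa\ge\lambda|D|+\|\theta\|+3|e|+\delta.$$
Put $\alpha=20\kappa$.

The directions are the elements of $D$, of weight $\lambda$, and two *selectors* $s,s'$ for each constraint, of weight $\alpha$. A point is a pair $(I,z)$, where $I$ is a set of selectors and $z\subseteq D$. The points with a given $I$ form the *face* $I$. The *gadget* of a constraint consists of the four faces
$$I_0=\emptyset,\qquad I_1=\{s\},\qquad I_2=\{s,s'\},\qquad I_3=\{s'\}.$$
The face $I_0$ is common to all gadgets. The terminals are the points $(\emptyset,z)$ with $z\in\Pi$, together with the six points $(I_i,\emptyset)$ and $(I_i,D)$, $1\le i\le3$, of each gadget.

The coordinates are those of $J$, and seven more for each gadget: three pairs and one padding coordinate. Given a candidate $T$, we define a map $f^T$ on $\Omega$. On the faces of a gadget it is given by the following table, where $\pi=\alpha-6\kappa-e\ge0$.

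| face | $J$ | pair 1 | pair 2 | pair 3 | padding |
|---|---|---|---|---|---|
| $I_0$ | $T(z)$ | $(\kappa,-\kappa)$ | $(0,0)$ | $(-\kappa,\kappa)$ | $0$ |
| $I_1$ | $\theta$ | $(u_1,v_1)$ | $(\kappa,-\kappa)$ | $(0,0)$ | $\pi$ |
| $I_2$ | $\theta$ | $(-\kappa,\kappa)$ | $(u_2,v_2)$ | $(\kappa,-\kappa)$ | $0$ |
| $I_3$ | $\theta'$ | $(0,0)$ | $(-\kappa,\kappa)$ | $(u_3,v_3)$ | $\pi$ |

On these faces, the seven coordinates of any other gadget keep their values from the face $\emptyset$. If $I$ belongs to no gadget, we set $f^T(I,z)=f^T(\emptyset,z)$.

It remains to define $u_i$ and $v_i$. Write $\xi=\|T(z)-\theta\|$ and $\xi'=\|T(z)-\theta'\|$, and set
$$\eta_1=\xi-e,\qquad\eta_2=\xi-2e,\qquad\eta_3=\xi-3e+\delta,$$
$$u_i=\frac{\lambda|z|+\eta_i}2,\qquad v_i=\frac{\lambda|z|-\eta_i}2.$$
Then $\eta_i=u_i-v_i$ and $|u_i|,|v_i|\le\kappa$. At the terminals, these formulas use only the values of $T$ on $\Pi$. We define $y$ by the same formulas with $\tau$ in place of $T$. Thus $f^T$ agrees with $y$ on $K$ for every candidate $T$.

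Fix $z$, and let $\ell_i$ be the distance between the rows $I_{i-1}$ and $I_i$ of the table, where $I_4=I_0$. For *arbitrary* real numbers $u_i,v_i$, with $\eta_i=u_i-v_i$, we have
$$
\begin{aligned}
\ell_1&\ge\alpha-e+\xi-\eta_1,&\qquad \ell_2&\ge\alpha-e+\eta_1-\eta_2,\\
\ell_3&\ge\alpha-e+\delta+\eta_2-\eta_3,&\qquad \ell_4&\ge\alpha-e+\eta_3+\xi'.
\end{aligned}\tag{2}
$$
Indeed, pair $i$ contributes at least $2\kappa-\eta_i$ to $\ell_i$, at least $2\kappa+\eta_i$ to $\ell_{i+1}$, and $2\kappa$ to the other two distances. The padding contributes $\pi$ to each. Equality holds in (2) when $|u_i|,|v_i|\le\kappa$ for all $i$. The four right-hand sides sum to $4\alpha-c+\xi+\xi'$.

**Claim 7.1.** *If $f$ is an extension on $\Omega$, then the system has a solution.*

For each face $I$ of a gadget, the entries of $y(I,D)-y(I,\emptyset)$ are non-negative and sum to $\lambda|D|$. For $I_0$ this is our assumption on $\tau$. For the other faces it holds because $\xi$ changes by at most $\|\tau(D)\|=\lambda|D|$ between $\emptyset$ and $D$.

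By Lemma 4, the $J$-part of $f(\emptyset,\cdot)$ is a candidate $T$, and all the constant entries of the table are also entries of $f$. So on each gadget $f$ has the form shown in the table, for some functions $u_i,v_i$ of $z$. Since $\ell_i\le\alpha$ for all $i$, summing (2) gives $\xi+\xi'\le c$ at every $z$. ◁

**Claim 7.2.** *Let $T$ be a candidate. Then $f^T$ moves by $\lambda$ along every edge whose direction is in $D$. If $T$ does not fail at $z$, then $f^T$ moves by at most $\alpha$ along every selector edge at $z$.*

When an element is added to $z$, the map $T$ moves by $\lambda$, so each $\eta_i$ changes by at most $\lambda$. Hence $u_i$ and $v_i$ increase by non-negative amounts with sum $\lambda$. This proves the first assertion.

For the second, equality holds in (2). It gives $\ell_1=\ell_2=\ell_3=\alpha$ and $\ell_4=\alpha-c+\xi+\xi'\le\alpha$. The rows $I_0$ and $I_2$ are at distance at most $\xi+12\kappa\le\alpha$. Hence every $f^T(I,z)$ is within $\alpha$ of $f^T(\emptyset,z)$. A selector edge is either a side of a gadget, or has an end in no gadget, and that end is mapped to $f^T(\emptyset,z)$. In both cases its image has length at most $\alpha$. ◁

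Claim 7.1 is (a). For (b), let $(I,z),(I',z')\in W$. Join them by a shortest path which first changes the selectors, at $z$, and then changes $z$ to $z'$. Claim 7.2 applies to every edge of this path. So the restriction of $f^T$ to $W$ is an extension. ∎

## 5 Local systems

We now pass to unknown functions with prescribed in-neighborhoods, as in [6].

A *matching* $M$ on $D$ is a set of disjoint pairs of elements of $D$. Let $\mathrm{dist}_M(z)$ be the number of pairs of $M$ with exactly one element in $z$. A family $\Pi\subseteq 2^D$ *separates* a family of disjoint sets if, for every ordered pair $P,P'$ of distinct members, some $N\in\Pi$ contains $P$ and is disjoint from $P'$.

A *local system* on $D$ consists of:

- unknown functions $\phi_1,\dots,\phi_r$, with non-empty *in-neighborhoods* $N_1,\dots,N_r\subseteq D$;
- matchings $M_1,\dots,M_g$ on $D$;
- a family $\Pi\subseteq2^D$ which separates every $M_h$, and which contains $\emptyset$, every $N_i$, every $\bigcup M_h$, and the complements of these sets;
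- a prescribed value in $\{0,1\}$ for each $\phi_i$ at each member of $\Pi$, equal to $0$ at $\emptyset$;
- constraints of the form
$$\sum_ia_i\phi_i(z)\le c+\sum_{h\in\mathcal M}\mathrm{dist}_{M_h}(z),\tag{3}$$
where $a_i\in\{-1,0,1\}$, $c\in\mathbb Z$ and $\mathcal M\subseteq[g]$.

A *candidate* is a tuple of functions $\phi_i:2^D\to\mathbb R$ taking the prescribed values, such that $\phi_i(z)$ depends only on $z\cap N_i$ and changes by at most $1$ along each edge. Failure at $z$ and solutions are defined as before.

In the next theorem, the number of terminals does not depend directly on $|D|$ or on the sizes of the matchings.

**Theorem 8.** *Given a local system with $q$ constraints, we can construct in polynomial time an extension problem $\mathcal E$ with $|\Pi|+6(r+g+q)$ terminals and the following properties.*

*(a) If the system has no solution, then some network with integer capacities violates $\mathcal E$.*

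*(b) If $H$ violates $\mathcal E$, then there is a set $Z$ of at most $|V(H)|$ configurations such that every candidate fails at some member of $Z$.*

*Proof.* We construct a graded system with $\lambda=r+g$. Its coordinates form $\lambda$ *groups*, with the following intended values.

- The group of $\phi_i$ has three coordinates:
$$T_i^+=\frac{|z\cap N_i|+\phi_i(z)}2,\qquad T_i^-=\frac{|z\cap N_i|-\phi_i(z)}2,\qquad T_i^0=|z\setminus N_i|.$$
- The group of $M_h$ has a coordinate $T_{h,P}=|z\cap P|$ for each $P\in M_h$, and one for $P=D\setminus\bigcup M_h$.

These formulas, applied to the prescribed values, define $\tau$ on $\Pi$. In each group the intended values sum to $|z|$. Also $\tau(\emptyset)=0$, and $\tau(D)\ge0$ because each $N_i$ is non-empty.

Order the groups cyclically. We impose $\lambda$ constraints, saying that the sum of each group is at most the sum of the next. For each constraint (3), we also impose
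$$\sum_ia_i(T_i^+-T_i^-)+\sum_{h\in\mathcal M}\sum_{P\in M_h}|T_{h,P}-1|\le c+\sum_{h\in\mathcal M}|M_h|.\tag{4}$$
Under the intended values, (4) is equivalent to (3), since $\mathrm{dist}_M(z)=\sum_{P\in M}\big(1-\big||z\cap P|-1\big|\big)$.

All these constraints can be put in the form (1). Each coordinate $x$ of a $\lambda$-graded map lies in $[0,b]$, where $b=\lambda|D|$, and it contributes $x$, $-x$, $|x-1|$ or $0$ to a constraint. Up to an additive constant, twice this contribution is $|x-\theta|+|x-\theta'|$, where $(\theta,\theta')$ is respectively $(0,0)$, $(b,b)$, $(1,1)$ or $(0,b)$.

**Claim 8.1.** *The intended values of a candidate $\phi$ form a candidate $T$, which fails at $z$ if and only if $\phi$ does.*

Adding an element of $N_i$ to $z$ changes $\phi_i$ by at most $1$, so $T_i^+$ and $T_i^-$ do not decrease. Adding any other element leaves them unchanged. The other coordinates are clearly non-decreasing. So $T$ is $\lambda$-graded, and it satisfies the cyclic constraints everywhere. ◁

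**Claim 8.2.** *If the graded system has a solution $T$, then the local system has a solution.*

By the cyclic constraints, every group sums to $|z|$. Each group comes with a partition of $D$ into *blocks*. For $\phi_i$, the blocks are $N_i$, with coordinates $T_i^\pm$, and $D\setminus N_i$, with coordinate $T_i^0$. For $M_h$, the blocks are the sets $P$ indexing its coordinates. In both cases $\Pi$ separates the blocks.

Fix a group, and let $T_P$ be the sum of the coordinates of the block $P$. Then $T_P(N)=|N\cap P|$ for $N\in\Pi$. For a block $P'\ne P$, choose $N\in\Pi$ containing $P$ and disjoint from $P'$. Monotonicity gives $0\le T_{P'}(P)\le T_{P'}(N)=0$. Since the group sums to $|z|$, it follows that $T_P(P)=|P|$.

Moreover, $T_P$ increases by at most $1$ along each edge. Hence
$$T_P(z)\ge T_P(z\cap P)\ge|P|-|P\setminus z|=|z\cap P|.$$
Both sides sum to $|z|$ over the blocks, so equality holds for every $P$.

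In particular, the coordinates of the matchings have their intended values, and $T_i^++T_i^-=|z\cap N_i|$. As $T_i^+$ and $T_i^-$ are non-decreasing, both depend only on $z\cap N_i$. Their difference $\phi_i=T_i^+-T_i^-$ changes by at most $1$ along each edge and takes the prescribed values. By (4), $\phi$ is a solution. ◁

Let $\mathcal E$ be given by Theorem 7. Part (a) follows from Claim 8.2, Theorem 7(a) and Lemma 3(b). For (b), take $W$ from Lemma 3(a), and let $Z=\{z:(I,z)\in W\text{ for some }I\}$. If some candidate failed at no member of $Z$, then Claim 8.1 and Theorem 7(b) would give an extension on $W$. ∎

## 6 Encoding computations with local systems

### 6.1 Separating the edges of a path

The matchings we need join consecutive cells of a register, so we must separate the edges of a path with few sets. Single points can be separated by labelling them with the middle layer of a cube [17]. The next lemma does the same for edges, with only a constant number of additional sets.

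The idea is to walk around the tree of suffixes of the middle layer. Higher nodes have shorter suffixes, which leaves room to record their height and their weight. Recording the weight is the device used in Berger codes [4].

**Lemma 9.** *There is a constant $C$ with the following property. For $m<\binom n{\lfloor n/2\rfloor}$, we can compute in time $2^{O(n)}$ a coloring of $[m]$ with $8$ colors and $n+C$ subsets $S_b$ of $[m+1]$ such that, whenever $l\ne l'$ have the same color, some $S_b$ contains $\{l,l+1\}$ and is disjoint from $\{l',l'+1\}$.*

*Proof.* Let $w=\lfloor n/2\rfloor$, and let $|u|$ denote the number of ones in a binary word $u$. For $0\le j\le n$, a *node of height $j$* is a binary word $u$ on the positions $j+1,\dots,n$ with $w-j\le|u|\le w$. For $j<n$, its parent is obtained by deleting the letter at position $j+1$. This defines a tree, rooted at the empty word, with $\binom nw$ nodes of height $0$.

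Take a prefix-free binary code for the pairs $(j,a)$ with $0\le a\le j$, in which the codeword of $(j,a)$ has length $O(\log(j+2))$ [10]. Replace each $0$ by $01$ and each $1$ by $10$. Then, for every ordered pair of distinct codewords, there is a position within both at which the first has a $1$ and the second has a $0$. For a node $u$ of height $j$, let $\mathrm{code}(u)$ be the codeword of $(j,w-|u|)$.

We give each node $u$ of height $j$ a binary *label* on the positions $1-C,\dots,n$. The positions above $j$ hold $u$. The other $C+j$ positions are split by parity into two *tracks*, numbered $0$ and $1$, each filled from the left. Track $j\bmod2$ holds $\mathrm{code}(u)$. The other track holds the code of the parent of $u$, if there is one. Unused positions hold $0$. Both codewords have length $O(\log(j+2))$, so they fit if the constant $C$ is large enough.

Consider a tree edge whose upper node $u$ has height $j$. The labels of its two ends both hold $u$ at the positions above $j$, and both hold $\mathrm{code}(u)$ at the start of track $j\bmod2$.

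Let $v_1,v_2,\dots$ be a depth-first walk which traverses each edge once in each direction. It has at least $\binom nw\ge m+1$ terms. Color $l\in[m]$ according to three bits describing the step from $v_l$ to $v_{l+1}$:

- the parity of the height of its upper node;
- the letter deleted from its lower node;
- whether it goes up or down.

For each position $b$, let $S_b$ be the set of $l\in[m+1]$ such that the label of $v_l$ has a $1$ at $b$.

Let $l\ne l'$ have the same color. The upper nodes $u,u'$ of these two steps are distinct, since the upper node and the color determine the step. If $\mathrm{code}(u)\ne\mathrm{code}(u')$, both codewords are on the same track. We take a position $b$ at which the first has a $1$ and the second has a $0$. Otherwise $u$ and $u'$ have the same height and the same number of ones. We then take a position $b$ at which $u$ has a $1$ and $u'$ has a $0$. In both cases $S_b$ is as required. ∎

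### 6.2 Encoding queue machines

A *queue machine* is a triple $Q=(\Sigma,\Delta,F)$, where $\Sigma$ is an alphabet with at least two letters, $\Delta\subseteq\Sigma^4$ and $F\subseteq\Sigma^2$. A word $w=w_1\cdots w_m$ is *final* if $(w_1,w_m)\in F$. For each $(w_1,w_m,\sigma,\sigma')\in\Delta$, the words
$$w_2\cdots w_m\sigma\qquad\text{and}\qquad w_2\cdots w_m\sigma'$$
form a *pair of successors* of $w$. The *accepted* words form the least set which contains the final words and every word having a pair of successors in the set.

An *exit* of a set $X\subseteq\Sigma^m$ is a word of $X$ which is final or has a pair of successors both outside $X$.

**Theorem 10.** *For every queue machine $Q$ there is a constant $C_Q$ with the following property. Given $n$, an integer $m$ with $3\le m<\binom n{\lfloor n/2\rfloor}$, and a word $w^0\in\Sigma^m$, we can construct in time $2^{O(n)}$ an extension problem $\mathcal E$ with at most $n+C_Q$ terminals such that:*

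*(a) if $w^0$ is accepted, then some network with integer capacities violates $\mathcal E$;*

*(b) if $H$ violates $\mathcal E$, then there is a set of at most $|V(H)|$ words which contains an exit of every $X\subseteq\Sigma^m$ with $w^0\in X$.*

*Proof.* We construct a local system on $D=\{0,1,2\}\times[m]\times\Sigma$. The set $\{i\}\times[m]\times\Sigma$ is *register* $i$, and $\{i\}\times\{l\}\times\Sigma$ is the *cell* $(i,l)$. In a configuration $z$, a cell *holds* the letter $\sigma$ if $(i,l,\sigma)$ is its only element in $z$. A register *holds* a word if its cells hold the letters of that word. The *window* is the union of the cells $(0,1)$, $(0,m)$, $(1,m)$ and $(2,m)$.

*Functions.* For $i\in\{0,1,2\}$, the function $\phi_i$ has register $i$ as its in-neighborhood. Two further functions $\chi$ and $\chi'$ have the window as their in-neighborhood. They act as filters, with the following intended values:

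- $\chi(z)=1$ if the four cells of the window hold, in the above order, a tuple of $\Delta$, and $\chi(z)=0$ otherwise;
- $\chi'(z)=1$ if the cells $(0,1)$ and $(0,m)$ hold a pair of $F$, and $\chi'(z)=0$ otherwise.

*Matchings.* Take the coloring and the sets $S_b$ of Lemma 9. For each $i\in\{1,2\}$, each $\sigma\in\Sigma$ and each color, we take two matchings, in which $l$ ranges over that color:
$$\big\{\{(i,l,\sigma),(0,l,\sigma)\}\big\}_l\qquad\text{and}\qquad\big\{\{(i,l,\sigma),(0,l+1,\sigma)\}\big\}_{l<m}.$$
Let $\mathrm{copy}_i$ be the sum of $\mathrm{dist}_M$ over the matchings of the first kind for $i$. Define $\mathrm{shift}_i$ likewise from the second kind. Then $\mathrm{copy}_i(z)=0$ if and only if registers $i$ and $0$ have the same content. Similarly, $\mathrm{shift}_i(z)=0$ if and only if the cells $(i,l)$ and $(0,l+1)$ have the same content for all $l<m$.

*Constraints.* There are four:
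$$\phi_i-\phi_0\le\mathrm{copy}_i\qquad(i=1,2),\tag{5}$$
$$\phi_0-\phi_1-\phi_2+\chi\le1+\mathrm{shift}_1+\mathrm{shift}_2,\tag{6}$$
$$\phi_0+\chi'\le1.\tag{7}$$

*Prescribed values.* The family $\Pi$ consists of:

- $\emptyset$, the in-neighborhoods, the sets $\bigcup M$ for all our matchings $M$, and the complements of these sets;
- all subsets of the window;
- for each $b$, the union of the cells $(i,l)$ with $l\in S_b\cap[m]$;
- the configuration $z^0$ in which register $0$ holds $w^0$ and the other registers are empty.

By Lemma 9, the sets in the third item separate every matching. We prescribe the intended values for $\chi$ and $\chi'$ on $\Pi$. We prescribe $\phi_0(z^0)=1$, and $0$ for all other values of $\phi_0,\phi_1,\phi_2$ on $\Pi$.

The numbers of functions, matchings and constraints depend only on $Q$, and so does an upper bound on $|\Pi|-n$. Theorem 8 therefore gives an extension problem $\mathcal E$ with at most $n+C_Q$ terminals.

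**Claim 10.1.** *If $w^0$ is accepted, then the system has no solution.*

Consider a solution. Since $\Pi$ contains all subsets of the window, $\chi$ and $\chi'$ have their intended values everywhere. Write $\phi_i(w)$ for the value of $\phi_i$ when register $i$ holds $w$. We show by induction that $\phi_0(w)\le0$ for every accepted word $w$.

If $w$ is final, this follows from (7). Otherwise $w$ has a pair of successors $u,v$ with $\phi_0(u)\le0$ and $\phi_0(v)\le0$. By (5), $\phi_1(u)\le0$ and $\phi_2(v)\le0$. Evaluating (6) where the three registers hold $w,u,v$ gives $\phi_0(w)\le\phi_1(u)+\phi_2(v)\le0$.

Taking $w=w^0$ contradicts the prescribed value at $z^0$. ◁

**Claim 10.2.** *For every $X\subseteq\Sigma^m$ containing $w^0$, there is a candidate which fails only at configurations where register $0$ holds an exit of $X$.*

Let $\phi_i(z)=1$ if register $i$ holds a word of $X$, and $\phi_i(z)=0$ otherwise. Give $\chi$ and $\chi'$ their intended values. All five functions have the right in-neighborhoods and take values in $\{0,1\}$.

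We check the prescribed values. Apart from register $0$ in $z^0$, every register in every member of $\Pi$ has a cell which is empty or full, and so holds no word. For the subsets of the window and the complement of the window, take cell $2$. For $\bigcup M$ and its complement, note that consecutive integers have different colors, so $M$ misses one of the first two cells of each register. The other cases are immediate. Thus we have a candidate.

Constraint (5) always holds, because $\phi_i=\phi_0$ whenever $\mathrm{copy}_i=0$. Constraint (7) is false only if register $0$ holds a final word of $X$. Constraint (6) is false only if
$$\phi_0=\chi=1\qquad\text{and}\qquad\phi_1=\phi_2=\mathrm{shift}_1=\mathrm{shift}_2=0.$$
In that case register $0$ holds a word of $X$, and the other two registers hold a pair of its successors, both outside $X$. ◁

Part (a) follows from Claim 10.1 and Theorem 8(a). For (b), take $Z$ from Theorem 8(b). By Claim 10.2, the words held by register $0$ in the members of $Z$ form the required set. ∎

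## 7 Size lower bound for mimicking networks

We apply Theorem 10 to a binary counter. Its run can be cut at any one step, so a violating network needs a vertex for every step.

*Proof of Theorem 1.* The upper bound is Theorem 5.

Let $\Sigma=\{0,1,\#\}\times\{0,1\}$. The second component of a letter is a carry. We describe a deterministic queue machine $Q$, that is, one in which each word has at most one pair of successors and the two successors are equal. Suppose that the first letter of the word has first component $s$, and that the last letter has carry $\gamma$.

- If $s\in\{0,1\}$, the new letter is $(s\oplus\gamma,\ s\wedge\gamma)$.
- If $s=\#$ and $\gamma=0$, the new letter is $(\#,1)$.
- If $s=\#$ and $\gamma=1$, the word is final and has no successors.

Given a large $k$, put
$$n=k-C_Q,\qquad m=\binom n{\lfloor n/2\rfloor}-1,\qquad w^0=(\#,0)(0,0)^{m-1}.$$
Each round of $m$ steps returns $\#$ to the front and adds $1$ to the number written on the other $m-1$ letters, least significant digit first. At the end of a round, the last carry is $1$ exactly when this addition overflows. So the run $w^0,w^1,\dots$ first reaches a final word at time $N=m2^{m-1}$. The words $w^0,\dots,w^N$ are distinct, since a repetition would make the run periodic before it reaches $w^N$.

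The word $w^0$ is accepted. By Theorem 10(a), some network $G$ with integer capacities and at most $k$ terminals violates $\mathcal E$.

Let $H$ be any network that mimics $G$. Then $H$ violates $\mathcal E$ too. For $0\le t\le N$, the only exit of $\{w^0,\dots,w^t\}$ is $w^t$. Theorem 10(b) therefore gives $|V(H)|\ge N+1$.

As $\mu$ is non-decreasing, $\mu(k)>m2^{m-1}$. Finally $m=\Theta(2^k/\sqrt k)$, because $C_Q$ is an absolute constant. ∎

## 8 Complexity lower bound for Cut Inequality

*Proof of Theorem 2.* Membership in EXPTIME is Theorem 6.

Alternating polynomial space equals EXPTIME [8]. By padding, some EXPTIME-complete language is accepted by a one-tape alternating Turing machine that stays between the end markers of its input. We may assume that each universal configuration has exactly two successors.

We simulate this machine by a queue machine $Q$ which rotates the tape. A *square* is a tape symbol, possibly marked with a state to indicate the head. A letter of $Q$ is a triple of squares. Consider a word whose letters have first components $d_1,\dots,d_m$, and whose last letter is $(d_m,a,a')$. It represents the cyclic tape $a\,a'\,d_1\cdots d_m$.

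From the first and last letters, $Q$ sees the three consecutive squares $a,a',d_1$. If $a'$ is unmarked, $Q$ appends $(a,a',d_1)$, which rotates the tape by one square. If $a'$ is marked, $Q$ applies a transition of the Turing machine to these three squares and appends the result. An existential state gives one tuple of $\Delta$ for each transition, with equal successors. A universal state gives one tuple containing both successors. An accepting state makes the word final. Thus an input is accepted if and only if the word $w^0$ representing its initial configuration is accepted.

Let $m\ge3$ be the length of $w^0$, and let $n$ be least such that $m<\binom n{\lfloor n/2\rfloor}$. Theorem 10 gives, in time polynomial in $m$, an extension problem $\mathcal E$ with $k\le n+C_Q$ terminals. Since $2^k=O(m\sqrt{\log m})$, we can list all the coefficients of $\mathsf A-\mathsf B$ in polynomial time, and scale them to integers.

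If $w^0$ is accepted, then the inequality $\mathsf A-\mathsf B\ge0$ is not valid, by Theorem 10(a). Otherwise, the set of non-accepted words of length $m$ contains $w^0$ and has no exit. By Theorem 10(b), no network violates $\mathcal E$, so the inequality is valid. Since EXPTIME is closed under complement, Cut Inequality is EXPTIME-hard. ∎
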